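\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\z}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}\newcommand{\fm}{\mathfrak m}\newcommand{\fb}{\mathfrak b}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\V}{\mathbf V}\newcommand{\Weyl}{\mathbb V}\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}\newcommand{\vac}{\mathbf 1}\newcommand{\lam}{\lambda}
\newcommand{\KL}{\mathrm{KL}}\newcommand{\IC}{\mathrm{IC}}\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\numberwithin{equation}{section}
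\title{Chiral algebras of class $\mathcal S$ in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be a simply connected simple group. The chiral algebra of class $\mathcal S$ of a punctured surface of genus $g$ is a conformal extension of $W$-algebras at the critical level. For every $G$, every $g$, and all nilpotent labels satisfying a positivity condition, we show that (1) it is finitely strongly generated, (2) it is quasi-lisse, and (3) its associated variety is the Higgs branch, as conjectured by Beem and Rastelli. We also compute, in all degrees, the BRST cohomology that attaches the handles.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a simply connected complex simple group of rank $r$, with Lie algebra $\g$, and let $f\in\g$ be nilpotent. Arakawa \cite{A1} proved that the center of the critical level $W$-algebra of $(\g,f)$ is the Feigin--Frenkel center, whatever $f$ is. Several such $W$-algebras may therefore be tensored over their common center. The 4d/2d duality \cite{BLL,BPRR} extends this product, for each genus $g$, to a conformal vertex algebra called the \emph{chiral algebra of class $\mathcal S$}.

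The genus zero algebra $\V_n$ was constructed in \cite{A3}. It carries $n$ commuting actions of $\widehat\g$ at the critical level, its \emph{legs}. Its classical counterpart is the Moore--Tachikawa variety $X_n$ of Ginzburg--Kazhdan (see \cite{CM}) and Braverman--Finkelberg--Nakajima \cite{BFN}. Let $n=b+2g\ge3$. Pairing off $2g$ of the legs, one sets
\[
\V_{g,b}=H^{\frac\infty2+\bullet}(\widehat\g^{\oplus g},\g^{\oplus g};\V_n),\qquad
X_{g,b}=(X_n/\!/\!/G^g)_{\rm red}.
\]
For nilpotent elements $\mathbf f=(f_1,\dots,f_b)$ with Slodowy slices $S_{f_k}$, put
\[
\V_{g,\mathbf f}=H_{f_1}\cdots H_{f_b}(\V_{g,b}),\qquad
X_{g,\mathbf f}=X_{g,b}\times_{\g^b}(S_{f_1}\times\dots\times S_{f_b}),
\]
where $H_{f_k}$ is the Drinfeld--Sokolov reduction of the $k$-th leg. The variety $X_{g,\mathbf f}$ is the \emph{Higgs branch}. Beem and Rastelli \cite{BR} conjectured that it is the associated variety of $\V_{g,\mathbf f}$, and that $\V_{g,\mathbf f}$ is \emph{quasi-lisse} \cite{AK}: finitely strongly generated, with finitely many symplectic leaves in its associated variety.

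Let $2x_k$ be the dominant neutral element of an $\mathfrak{sl}_2$-triple for the orbit of $f_k$. We impose the following condition, which makes the conformal weights positive:
\begin{equation}\label{good}
\langle\lam,(2g-2+b)\rho^\vee-x_1-\dots-x_b\rangle>0\quad\text{for all dominant weights }\lam\neq0 .
\end{equation}

\begin{Th}\label{main}
Assume \eqref{good}. Then the vertex superalgebra $\V_{g,\mathbf f}$ is finitely strongly generated and quasi-lisse, and its associated variety is isomorphic to $X_{g,\mathbf f}$ as a Poisson variety.
\end{Th}

Our concern is the case $g\ge1$. For $g=0$ the associated variety is treated in \cite{A3}, where the quasi-lisse property is conjectured; our proof covers that case and does not assume it. For $g\ge1$ the moment map is not flat, and the cohomology has infinitely many nonzero degrees. Generators for $G=SL_2$, $g=2$, $b=0$ were conjectured in \cite{KN}. Related reductions of free fields are studied in \cite{AKM,ADS,He}.

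The cohomology itself is given by the next theorem. Let $\Weyl_\lam$ be the Weyl module at the critical level, and put
\[
\Delta_\lam=(n-2)\langle\lam,\rho^\vee\rangle,\qquad
e_\lam(u)=\prod_{j\ge1}(1+uq^j)^r\Big/\prod_{\alpha>0}(1+uq^{\langle\lam+\rho,\alpha^\vee\rangle}).
\]

\begin{Th}\label{main2}
The vertex superalgebra $\V_{g,b}$ is simple. With $u$ recording the cohomological degree,
\[
\tr_{\V_{g,b}}(q^{L_0}u^{\deg}z_1\cdots z_b)=\sum_{\lam\in P_+}q^{\Delta_\lam}e_\lam(-1)^{b-2}\bigl(e_\lam(u)e_\lam(u^{-1})\bigr)^g\prod_{k=1}^b\ch\Weyl_\lam(q,z_k).
\]
\end{Th}

At $u=-1$ this is the known Schur index. The odd fields behind the formula come from the work of Frenkel and Teleman \cite{FT}.

Theorem \ref{main} is proved as follows. Strong generators are dual to singular vectors on which all fields have poles of bounded order. The simplicity of the spectrum of the Gaudin model carries this bound across the handles, to a single Weyl module. There $D$-modules on the affine Grassmannian bound the degree of the vector. Finally, an estimate for correlation functions excludes extra components of the associated variety.

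\section{Filtrations and Moore--Tachikawa varieties}
Vertex algebras may be super. For $a$ of weight $\Delta_a$ we write $a(z)=\sum a_{(m)}z^{-m-1}=\sum a_mz^{-m-\Delta_a}$. Let $C_2(V)$ be the span of the $a_{(-m)}v$ with $m\ge2$, let $R_V=V/C_2(V)$, and let $X_V$ be its reduced spectrum. We call $V$ \emph{conical} if its weights lie in $\frac12\Z_{\ge0}$ and $V_0=\C\vac$. Homogeneous elements then strongly generate $V$ if and only if they generate $R_V$ \cite{Li2}.

Fix $B=TN\subset G$. Let $E_\lam$ be the simple $G$-module of highest weight $\lam\in P_+$, let $\varpi_i$ be the fundamental weights, and let $\tau$ be the diagram automorphism $-w_0$. Put $\g_\pm=t^{\pm1}\g[t^{\pm1}]$. A vector is \emph{singular} if $\g_+$ kills it. Let $\KL$ be the category of $G[[t]]$-integrable modules at the critical level. Choose generators $P_1,\dots,P_r$ of the Feigin--Frenkel center $\z$ that are quasi-primary eigenvectors of $\tau$, of weights $2=d_1\le\dots\le d_r=h$. Put $Z=\C[P_{i,m}:m\in\Z]$, and write $H_{DS}$ for the principal reduction.

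\begin{Th}[\cite{FG1,FG2}]\label{FG}
\begin{enumerate}
\item $Z$ maps onto $\z_\lam=\End\Weyl_\lam$. This is the ring of functions on the ${}^L\g$-opers of the form $\partial_t+\sum_it^{\langle\lam,\alpha_i^\vee\rangle}f_i+{}^L\fb[[t]]$. It is a graded polynomial ring with character $e_\lam(-1)^{-1}$.
\item $\Weyl_\lam$ is free over $\z_\lam$, and $L_\lam=\Weyl_\lam/\fm_\lam\Weyl_\lam$ is simple, where $\fm_\lam$ is the graded maximal ideal.
\item $H_{DS}$ is an exact, fully faithful functor from $\KL$ to $Z$-modules. It sends $\Weyl_\lam$ to $\z_\lam$, and the highest weight vector to $1$.
\end{enumerate}
\end{Th}

A graded $M\in\KL$ is thus a sum of blocks $M^\lam$ with composition factors $L_\lam$. Its singular highest weight vectors of weight $\lam$ correspond bijectively to the vectors of $H_{DS}(M)$ on which $Z$ acts through $\z_\lam$. Put $\ft_\lam=\fm_\lam/\fm_\lam^2$. In degree $m$ it is spanned by the $P_{i,-m}$.

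Let $\D$ be the algebra of chiral differential operators on $G$ at the critical level, $W=H_{DS}(\D)$, and $S\cong\g/\!/G$ the Kostant slice. By definition, $\V_n$ is the degree zero BRST cohomology of $W^{\otimes n}$ for the constraints that equate the $n$ copies of each $P_i$. We twist legs by $\tau$ where necessary, so that all $n$ actions of $Z$ coincide.

\begin{Th}[\cite{A3}]\label{Ara}
For the Li filtration, $\gr W$ is the ring of functions on the jet scheme $(G\times S)_\infty$. One has $\V_2\cong\D$, and $H_{DS}(\V_n)\cong\V_{n-1}$ for any leg. For $n\ge3$, $\V_n$ is simple, conformal and conical, with character $\sum_\lam q^{\Delta_\lam}e_\lam(-1)^{n-2}\prod_{k=1}^n\ch\Weyl_\lam(q,z_k)$.
\end{Th}

The singular vectors of $\D$ for one leg form $\bigoplus E_\lam\otimes\Weyl_\lam$. Hence, for $n\ge2$, the vectors of $\V_n$ that are singular for all legs form
\begin{equation}\label{sing}
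\bigoplus_\lam\z_\lam\otimes Q_\lam,
\end{equation}
where $Q_\lam\cong E_\lam^{\otimes n}$ is the lowest weight space of $\V_n^\lam$, of weight $\Delta_\lam$. Now let $n\ge3$. A $G^n$-invariant vector of weight one is singular, hence zero. So $L_1$ kills the weight one space, and $\V_n$ has a nondegenerate invariant form \cite{Li1}.

Let $J\to S$ be the group scheme of centralizers and $J^{n-1}$ the kernel of the product $J^n\to J$. Then $X_n^\circ=(G^n\times S)/J^{n-1}$ is smooth and symplectic. The moment maps $\xi=(\xi_1,\dots,\xi_n)$ make it a $J$-torsor over the variety of $n$-tuples of conjugate regular elements, so it is quasi-affine. One has $X_n=\Spec A$, where $A=\C[X_n^\circ]$.

\begin{Pro}\label{zero}
\begin{enumerate}
\item $A$ is finitely generated, and $A/(\xi)=\bigoplus E_\lam^{\otimes n}$ with the Cartan product.
\item The Li filtration of the BRST complex induces a filtration $F$ of $\V_n$ such that $\gr^0\V_n=A$ and each $\gr^p\V_n$ is a finite $A$-module.
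\item The invariant form identifies $\bigoplus Q_\lam$ with the graded dual of $A/(\xi)$. In particular $Q_\lam\perp F^1\V_n$.
\end{enumerate}
\end{Pro}
\begin{proof}
We use ${}^LG[[t]]$-equivariant sheaves on the affine Grassmannian of ${}^LG$, with orbits $j_\lam:\Gr^\lam\to\Gr$. By \cite{Bap} and \cite[\S5]{BFN},
\[
(A\otimes E_{\lam_1}\otimes\dots\otimes E_{\lam_n})^{G^n}\cong H^\bullet(\IC_{\lam_1}\otimes^!\dots\otimes^!\IC_{\lam_n}).
\]
Here the degree is twice the weight, and the isomorphism is compatible with $\Ext^\bullet(\IC_\lam,\IC_\nu)\cong(\C[\g]\otimes\Hom(E_\lam,E_\nu))^G$ \cite{BF}. Filter by supports. By parity vanishing, the piece at $\Gr^\lam$ is, up to shift, the tensor product of the $H^\bullet(j_\lam^!\IC_{\lam_k})$ over $H^\bullet(\Gr^\lam)$, and $\Ext^\bullet(\IC_\lam,\IC_\nu)$ maps onto $H^\bullet(j_\lam^!\IC_\nu)$. When all $\lam_k=\lam$, this piece has one generator, of degree $2\Delta_\lam$.

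Lifting these generators, and relabelling by $\tau$, we obtain copies $Q'_\lam\subset A$ of $E_\lam^{\otimes n}$ of weight $\Delta_\lam$ such that $A=\sum_\lam\C[\g^n]Q'_\lam$. Since $\Ext^\bullet(\IC_\lam,\IC_\lam)$ acts on the piece at $\Gr^\lam$ through $H^\bullet(\Gr^\lam)$, we also have:
\begin{itemize}
\item[$(*)$] modulo $\sum_{\nu<\lam}\C[\g^n]Q'_\nu$, an element of $(\C[\g]\otimes\End E_\lam)^G$ acts on $Q'_\lam$ in the same way through every leg.
\end{itemize}

The constraints cut out $G^n\times S$ transversally in $(G\times S)^n$, and their flows generate $J^{n-1}$. So the associated graded BRST complex has zeroth cohomology $\C[(X_n^\circ)_\infty]$. Thus $\gr^0\V_n\subset A$, and $\gr^p\V_n$ is a subquotient of the sections of a vector bundle on $X_n^\circ$.

Let $Q_\lam^+\in A$ be the image of the highest weight vector of $Q_\lam$. Let $U$ be the $G^n$-module generated by $Q_\lam^+$, or by the product of $Q_{\varpi_i}^+$'s of the same weight. Reducing the legs $3,\dots,n$ gives an equivariant algebra map from $\C[G]\subset\D$ to the functions on $\{\xi_3,\dots,\xi_n\in S\}$. On this locus the generator of $U$ is a nonzero matrix coefficient of $E_\lam$. Take a nonempty fiber of $\xi$ in the locus, with $\xi_1\in\h$ regular. The torus $T$ of the first leg acts on it, and $U$ contains a function of weight $\lam$ that is nonzero on it.

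On the other hand, an element of $(\xi)$ of conformal weight $\Delta_\lam$ involves only $Q'_\nu$ with $\Delta_\nu<\Delta_\lam$, and $\lam$ is not a weight of such $E_\nu$. Hence $U$ maps isomorphically onto the $\lam$-component of $A/(\xi)$. This proves (1) and $\gr^0\V_n=A$.

The variety $X_n$ is normal and $X_n\setminus X_n^\circ$ has codimension at least two, so (2) follows. A homogeneous functional on $A/(\xi)$ is represented by a singular vector of the lowest possible weight, which gives (3).
\end{proof}

Call the first $b$ legs \emph{outer} and the others \emph{inner}. In each inner pair we take the diagonal action, with the second leg twisted by $\tau$. For a module $M$ over the inner legs, let $C(M)$ be the relative BRST complex, $d$ its differential, and $H(M)$ its cohomology. Put $V=H(\V_n)=\V_{g,b}$. The ghosts have positive weight, so $V$ is conical. It has a nondegenerate invariant form by Poincar\'e duality \cite{FGZ}. The space $\bar Q_\lam=Q_\lam^{G^g}\cong E_\lam^{\otimes b}$ consists of cocycles and is the lowest weight space of $V^\lam$.

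\emph{Until Section \ref{end} we assume $b\ge2$.} Let $I\subset A$ be the ideal generated by the moment map of $G^g$. Put $\bar A=(A/I)^{G^g}$ and $X=X_{g,b}$. In $\bar A$ and $R_V$, the symbol $\xi$ refers to the outer legs.

\begin{Pro}\label{bar}
There is a Poisson surjection $R_V\to\bar A$. The ring $\bar A/(\xi)$ is $\bigoplus E_\lam^{\otimes b}$ with the Cartan product, and $\bigoplus\bar Q_\lam$ is its graded dual. For the filtration $F$ induced from $C(\V_n)$, each $\gr^pV$ is a finite $\bar A$-module, and $\gr^0V\to\bar A$ has nilpotent kernel.
\end{Pro}
\begin{proof}
Modulo $I$, an invariant in $\C[\g^n]Q'_\lam$ is a $\C[\g^b]$-combination of elements obtained by applying $(\C[\g]\otimes\End E_\lam)^G$ to one leg of each pair and contracting the pairs. By $(*)$ these operators can be moved to an outer leg. By induction on $\lam$, we get $\bar A=\sum\C[\g^b](Q'_\lam)^{G^g}$. So the surjection $\bar A/(\xi)\to(A/(\xi))^{G^g}$ is bijective, and the outer currents and the $\bar Q_\lam$ generate $\bar A$. The duality follows from Proposition \ref{zero}(3).

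The complex $\gr^0C(\V_n)$ is the invariant Koszul complex of the moment map. It is bounded, lies in nonpositive degrees, and has $H^0=\bar A$. The cohomology of $\gr^pC(\V_n)$ is finite over $\bar A$ by Proposition \ref{zero}(2). Since generators of $\bar A$ lift to cocycles, $\gr^pV$ is a subquotient of this $\bar A$-module.
\end{proof}

Let $\delta\in\z$ be the polynomial in the $P_i$ whose symbol is the discriminant, and let $\ell$ be the number of positive roots. The first step of the next proof is in the spirit of \cite{Bel}.

\begin{Pro}\label{leaves}
$X$ has finitely many symplectic leaves. The locus $\delta\ne0$ is a single leaf, of dimension $2b\ell+2r$.
\end{Pro}
\begin{proof}
We first show that $X_n$ has symplectic singularities, and hence finitely many leaves \cite{Kal}. Let $Y$ be the quotient by $T^{n-1}$ of the $n$-th fiber power of $G\times_N\fb$ over $\h$. It is symplectic, with moment map $x:Y\to\h$ for $T$, and $Y/T$ is proper over $\g^n$. A regular element, together with a point of $\h$ above it, determines a Borel subalgebra. This gives a morphism $X_n^\circ\times_S\h\to Y$, which is a symplectic isomorphism over the regular part of $\h$.

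It suffices to show that the symplectic form $\omega$ is regular at each divisorial valuation $v$ centered on $X_n\times_S\h$. By properness, $v$ has a center on $Y/T$. Trivialize $Y$ near it, with fiber coordinate $t\in T$. Then $\omega$ is a regular form plus $\langle dx\wedge d\log t\rangle$. Let $L$ be the Levi subgroup whose roots vanish at the center of $v$ in $\h$, and let $\chi$ be a character of $L$. Where the other roots are invertible, the line bundle of $\chi$ on $Y/T$ comes from the affine variety $(G/L)^n$, so it is globally generated. Its sections are regular functions on the corresponding open subset of $X_n\times_S\h$. Hence $v(t^{\pm\chi})\ge0$. The cocharacter $v(t)$ therefore lies in the span of the coroots of $L$. So $\langle x,v(t)\rangle$ vanishes on the divisor, and $\omega$ is regular.

Next, partition the points of $\Spec A/I$ that have closed $G^g$-orbits by their leaf and their stabilizer $\Gamma$. Up to conjugacy there are finitely many pieces. By Luna's slice theorem, the Hamiltonian vector fields of invariant functions span the $\Gamma$-fixed tangent vectors to the leaf that are orthogonal to the orbit. These include the tangent space of the piece. So each connected component of a piece maps into one leaf of $X$.

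Finally, the locus $\delta\ne0$ in $X$ is irreducible, and its fibers over $S$ are the orbits $G^b/T^{b-1}$. The Hamiltonian vector fields of the $P_i$ are independent there. So each leaf submerges onto $S$, and is therefore open.
\end{proof}

\section{BRST cohomology of a handle}
Regard $P_i$ as an element of $U(\g_-)$, and let it act on $\Weyl_\lam=U(\g_-)\otimes E_\lam$ at level $-h^\vee+\epsilon$. For $m>0$ the mode $P_{i,m}$ vanishes at $\epsilon=0$. Let $D_{i,m}$ be its derivative there.

\begin{Lem}\label{D}
The commutator with $D_{i,m}$ is a derivation of $\z_\lam$ of degree $-m$. At the origin, these derivations span the dual of $(\ft_\lam)_m$. In particular, no homogeneous element of positive degree, other than $0$, is killed by all of them.
\end{Lem}
\begin{proof}
We have $[D_{i,m},z]=\{P_{i,m},z\}$, the Poisson bracket obtained by varying the level. By \cite{FF} it is, up to a scalar, the Drinfeld--Sokolov bracket on opers. The Hamiltonian vectors at an oper $\nabla$ are thus the classes of those $\nabla y$, $y\in{}^L\g((t))$, that lie in ${}^L\fb((t))$. A tangent vector to $\Spec\z_\lam$ is represented by an element of ${}^L\fb[[t]]$. It has the form $\nabla y$ because $\nabla$ is regular. Now take homogeneous components.
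\end{proof}

Consider one pair of legs, and the complex $C(\Weyl_0\otimes\Weyl_0)$ at the levels $-h^\vee\pm\epsilon$. The element $\theta_i=\epsilon^{-1}d(P_i\otimes1)|_{\epsilon=0}$ is a cocycle of degree $1$; cf.\ \cite{FT}.

At $\epsilon=0$, Shapiro's lemma identifies $H^0$ with $\z$ through either factor. The two identifications agree, as one sees by mapping to $H(\V_2\otimes\Weyl_0)\cong\Weyl_0$ \cite{AG}. Choose $\eta_i$ of degree $-1$ and weight $d_i$ with
\[
d\eta_i=P_i\otimes1-1\otimes P_i .
\]
Then $\theta_i$ and $\eta_i$ define elements of the vertex algebra $\mathcal G=H(\Weyl_0\otimes_\z\Weyl_0)$. This algebra acts on $H(M)$ whenever the two actions of $Z$ on $M$ agree.

\begin{Pro}\label{fock}
The space $\F_\lam=H(L_\lam\otimes L_\lam)$ is $\bigwedge\ft_\lam\otimes\bigwedge\ft_\lam^*$. The two sets of generators have cohomological degrees $-1$ and $1$, and each has the weights of $\ft_\lam$. For $m>0$, the operators $\theta_{i,m}$ and $\eta_{i,m}$ span the contractions of the generators of weight $m$. Moreover, $\F_\lam$ is a simple graded $\mathcal G$-module.
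\end{Pro}
\begin{proof}
Write $\z_\lam=\C[u_1,u_2,\dots]$. Resolve the first factor by the Koszul complex $K=\Weyl_\lam\otimes\bigwedge\ft_\lam$, with differential $\partial=\sum u_k\iota_k$. The twisted second factor is the contragredient of $L_\lam$, so it has the coresolution $K^\vee$. Since $\Weyl_\lam$ is free over $\g_-$ and $\Weyl_\lam^\vee$ is cofree over $\g_+$, the cohomology of $\Weyl_\lam\otimes\Weyl_\lam^\vee$ is $\C$. The $u_k$ act on it by zero. So the spectral sequence of the Koszul degree gives the first assertion.

On $C(K\otimes K^\vee)$ we have $\theta_{i,m}=[d,D_{i,m}]$. Hence $\theta_{i,m}$ is homotopic to
\[
-[\partial,D_{i,m}]=\sum_k\{P_{i,m},u_k\}\iota_k .
\]
By Lemma \ref{D}, these induce all the contractions of $(\ft_\lam)_m$.

The mode $P_{i,m}$ is zero on $K$. On $K^\vee$ it is, up to sign, the transpose of $P_{i,-m}$. So $\eta_{i,m}$ becomes a chain map after adding the transpose of the Koszul homotopy of $P_{i,-m}$. This added term lowers the Koszul degree, and it alone determines the map on cohomology. It induces the contraction of $\ft^*_\lam$ with the class of $P_{i,-m}$.

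Consequently every nonzero graded submodule contains the lowest weight line. The same holds for the contragredient module $\F_{\tau\lam}$. So $\F_\lam$ is generated by that line, and is simple.
\end{proof}

\begin{Pro}\label{exact}
The functor $H$ is exact on the category of graded modules in $\KL$ over the inner legs that have finite-dimensional weight spaces, weights bounded below, and equal actions of $Z$.
\end{Pro}
\begin{proof}
Argue first by induction on the length. By Proposition \ref{fock}, a connecting homomorphism is a map of degree one between $\mathcal G^{\otimes g}$-modules whose composition factors $\F_\lam^{\otimes g}$ all have their lowest weight in degree zero. So it vanishes.

In general, $C(M)$ in weight $\Delta$ depends only on $M_{\le\Delta}$. Replace the middle term of a short exact sequence by the submodule generated by $M_{\le\Delta}$, modulo its largest submodule in weights $>\Delta$. This subquotient has finite length by Theorem \ref{FG}.
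\end{proof}

Let $M_\lam\subset\V_n^\lam$ be the space of singular highest weight vectors for the outer legs. By Proposition \ref{exact}, $H(M_\lam)$ is the space of singular highest weight vectors of $V^\lam$. Reducing all the inner legs of $M_\lam$ gives $\z_\lam$, by \eqref{sing} for $\V_b$. Hence $M_\lam$ is generated by $M_\lam\cap Q_\lam$ under the inner currents, and its filtration by the $(\z_\lam)_{\ge e}M_\lam$ has associated graded $\z_\lam\otimes L_\lam^{\otimes2g}$. Therefore
\begin{equation}\label{grH}
\gr H(M_\lam)=\z_\lam\otimes\F_\lam^{\otimes g}.
\end{equation}

We next compare poles in $V$ with poles in one Weyl module. Let $\mathcal F=U(\g_-)\otimes E_\mu[z]\otimes E_\lam$ be the $\widehat\g$-module induced from $E_\mu[z]\otimes E_\lam$, where $\g[t]$ acts by evaluation at $z$ and at $0$. Define $\iota:E_\mu\otimes\Weyl_\lam\to\mathcal F[z^{-1}]$ as the identity on $E_\mu\otimes E_\lam$, together with
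\[
\iota(v\otimes x_m\psi)=x_m\iota(v\otimes\psi)-z^m\iota(xv\otimes\psi).
\]
Say that $\psi\in\Weyl_\lam$ has \emph{order at most $K$} if $\iota(E_\mu\otimes\psi)\subset z^{-K}\mathcal F$ for all fundamental $\mu$.

\begin{Pro}\label{transfer}
Let $P\in\z_\lam$. If $\bar Q_\mu(z)P\bar Q_\lam\subset z^{-K}V[[z]]$ for all fundamental $\mu$, then $PE_\lam\subset\Weyl_\lam$ has order at most $K$.
\end{Pro}
\begin{proof}
Let $\mathcal H=\Hom_G(E_\mu\otimes E_\lam,E_\nu)$. Its elements extend uniquely to maps on $E_\mu\otimes\Weyl_\lam$ that vanish on the image of $\g_-$, where $\g_-$ acts on $E_\mu$ by evaluation at $1$. So $\z_\lam$ acts on $\mathcal H$, and its image is the Gaudin algebra \cite{FFRe}. For real marked points this algebra has simple spectrum, and it is generated by operators that are symmetric for the Shapovalov form \cite{FFRy,Ryb}. Thus $\mathcal H$ has an eigenbasis $p_\beta$ with $(p_\beta,p_\beta)\ne0$.

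The $Q_\nu$-component of $Q_\mu(1)Q_\lam$ is a tensor $c^{(n)}\in\mathcal H^{\otimes n}$. All legs have the same action of $Z$, so $c^{(n)}=\sum c_\beta p_\beta^{\otimes n}$. We claim that no $c_\beta$ vanishes.

Suppose that $P'\in\z_\lam$ kills $c^{(n)}$. Then $Q_\mu(1)P'Q_\lam$ has no $Q_\nu$-component, and it is stable under $\g[t]^{\oplus n}$. So its homogeneous components in $\V_n^\nu$ lie in a graded submodule that does not meet $Q_\nu$. Reducing $n-2$ legs turns this submodule into a submodule of $\D^\nu$ with positive weights. Hence $P'$ kills $c^{(2)}$. But $c^{(2)}$ is the product in $\C[G]$, which is a nondegenerate tensor. So $P'$ is zero on $\mathcal H$, and the claim follows.

The corresponding tensor for $V$ is obtained by contracting the inner pairs. Up to a nonzero scalar it is
\[
\sum_\beta c_\beta\,(p_\beta,p_\beta)^g\,p_\beta^{\otimes b}.
\]
It is nondegenerate in the first leg, because $b\ge2$.

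Fix vectors in the other outer legs of $\bar Q_\mu$ and $\bar Q_\lam$. The vertex operator then has the form $\mathcal Y\circ\iota$, for a homomorphism $\mathcal Y:\mathcal F[z^{-1}]\to V((z))$. On $\mathcal F$, its $V^\nu$-component is divisible by $z^{m_\nu}$, where $m_\nu=\Delta_\nu-\Delta_\lam-\Delta_\mu\le0$. The coefficient of $z^{m_\nu}$ is a homomorphism from $\mathcal F/z\mathcal F$, a direct sum of Weyl modules, to $V^\nu$.

These homomorphisms, for all $\nu$ and all choices of vectors, are jointly injective on singular vectors, by the nondegeneracy above and \eqref{grH}. So they are jointly injective. A pole of $\iota(v\otimes\psi)$ therefore produces a pole of at least the same order in $V$.
\end{proof}

\section{Singular vectors with bounded poles}
\begin{Pro}\label{star}
For each $K$ there is $e(K)$ such that, for all $\lam$, every nonzero homogeneous singular vector of $\Weyl_\lam$ of order at most $K$ has degree at most $e(K)$.
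\end{Pro}

Let $\mathcal X$ be the quotient of the Kac--Moody extension of $G((t))$ by the first congruence subgroup of $G[[t]]$. It is a $G\times\Gm$-torsor over the affine Grassmannian of $G$. Its big cell $\Omega=G[t^{-1}]\times\Gm$ is the nonvanishing locus of a function.

Integrate over $G\times\Gm$ against a matrix coefficient and a character, and apply $U(\g_-)$. At any integral level, this identifies $\Weyl_\lam\otimes E_\lam^*$ with a space of distributions on $\Omega$. We fix a highest weight vector of $E_\lam^*$.

Call $Y\subset\mathcal X$ \emph{admissible} if it is the preimage of a closed subscheme of finite type that is stable under $G[[t]]$ and loop rotation. The map $\iota$ is given by the coproduct of $U(\g_-)$. Hence a vector has order at most $K$ exactly when it is killed by the coefficients of $t^{-m}$, $m>K$, in the matrix entries of the fundamental representations. This means that it is supported, scheme-theoretically, on a certain admissible $Y_0$ independent of $\lam$.

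Let $\Gamma=(\mathrm{Iw}\rtimes\Gm)\times B\times\Gm$, where $\mathrm{Iw}$ is the Iwahori subgroup. It has finitely many orbits $O$ in each admissible $Y$, and each orbit contains a lift $y$ of an element of the affine Weyl group. Fix a cocharacter of $T\times\Gm\subset\mathrm{Iw}\rtimes\Gm$ with positive weights on $\g((t))/\mathrm{Lie}\,\mathrm{Iw}$. Complete it to a cocharacter $\sigma_O$ of $\Gamma$ that fixes $y$. Its weights on $T_y\mathcal X/T_yO$ are positive. Let $c_O$ be its weight on the fiber of the canonical bundle $\omega_O$ at $y$.

\begin{Lem}\label{bf}
For each admissible $Y$ there is $m(Y)$ with the following property. Let $\psi\ne0$ be a homogeneous singular highest weight vector, of any weight $\lam$, supported on $Y$. Then, for some $O\subset Y$, the eigenvalue of $\sigma_O$ on $\psi$ lies in $c_O+\{0,\dots,m(Y)\}$.
\end{Lem}
\begin{proof}
This is a $b$-function argument. The scheme $Y$ is quasi-affine, and $\Gamma$ acts through a solvable algebraic quotient. Let $\mathfrak u$ be the Lie algebra of its unipotent radical. Embed $Y$ equivariantly, as a closed subscheme, in an open subset $\mathcal E$ of a representation, so that $Y\cap\Omega$ is closed in a principal affine open subset. Consider the right $D_{\mathcal E}$-module with one generator $u$, killed by the ideal $I_Y$ and by $\mathfrak u$. The distribution $\psi$ satisfies the same equations. So it suffices to show that $u$ is killed by a product of factors $\sigma_O-c_O-m$ with $m\in\Z_{\ge0}$.

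Let $u'$ be a section killed by $I_Y$ and $\mathfrak u$. Suppose it is supported on a closed union of orbits in which $O$ is open, and remove the other orbits of this union. Then $u'$ is a $\mathfrak u$-invariant homomorphism from $\mathcal O/(I_Y+I_O^k)$ to our module, for some $k$. This equivariant sheaf has a filtration by equivariant line bundles $\mathcal L$ on $O$, whose weights $-m$ at $y$ are nonpositive. We are reduced to $\mathfrak u$-invariant sections of $\mathcal N\otimes\omega_O\otimes\mathcal L^{-1}$, where $\mathcal N$ is a left $D_O$-module.

Locally on $O$, the element $\sigma_O$ differs from a section of $\mathcal O_O\otimes\mathfrak u$ by a section of the bundle of stabilizers. The latter acts by zero on $\mathcal N$, and by $c_O+m$ on $\omega_O\otimes\mathcal L^{-1}$. So a product of the required factors removes $O$ from the support of $u'$. The result is still killed by $I_Y$ and $\mathfrak u$. We conclude by induction on the number of orbits.
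\end{proof}

\begin{proof}[Proof of Proposition \ref{star}]
Let $Y$ be admissible. Distributions supported on $Y$ are preserved by $\g[t]$, and are killed by $t^M\g[t]$ for some $M$. Write $P_{i,m}$ as a sum of normally ordered monomials of length at most $d_i$. Only finitely many of them act on these distributions, and none does if $m>d_iM$. Each negative mode moves the support into an admissible infinitesimal thickening. All this holds at every integral level, and so it holds for $D_{i,m}$.

We obtain admissible schemes $Y_0\subset Y_1\subset\cdots$ with the same underlying set, and integers $m_k$, all independent of $\lam$. The operator $D_{i,m}$ maps distributions on $Y_k$ to distributions on $Y_{k+1}$, and kills them if $m>m_k$.

Suppose the degrees are unbounded. By Lemma \ref{D} there are arbitrarily long chains $\psi_0,\psi_1,\dots$ of nonzero singular highest weight vectors, with $\psi_k$ supported on $Y_k$. Along a chain $\lam$ is constant and the degree strictly decreases. Lemma \ref{bf} attaches to $\psi_k$ a label $(O_k,l_k)$, with $0\le l_k\le m(Y_k)$. If $k<k'$ and $O_k=O_{k'}$, then $l_k>l_{k'}$. By K\"onig's lemma there is an infinite sequence of labels with this property. That is impossible, since there are only finitely many orbits.
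\end{proof}

Write $\g_-V$ for the sum over the outer legs.

\begin{Pro}\label{fg}
We have $F^pV\subset C_2(V)+\g_-V$ for large $p$. Consequently $V$ is finitely strongly generated, and $X_V$ and $X$ have the same fiber over $\xi=0$.
\end{Pro}
\begin{proof}
The orthogonal complement of $C_2(V)+\g_-V$ consists of singular vectors. As a $G^b$-module it is generated by homogeneous vectors $\phi\in H(M_\lam)$. Let $\phi\neq0$ have weight $\Delta_\lam+e$. By the formula for adjoint modes,
\begin{equation}\label{smooth}
a_m\phi=0\quad\text{for all homogeneous $a\in V$ and all }m>\Delta_a .
\end{equation}
Apply this to the fields $\theta_i,\eta_i$ of every handle. By Proposition \ref{fock}, the leading term of $\phi$ in \eqref{grH} involves only odd generators of weight at most $h$. So some product of at most $2grh$ modes $\theta_{i,m},\eta_{i,m}$, with $0<m\le h$, maps $\phi$ to a nonzero vector of $P\bar Q_\lam$. Here $P\in\z_\lam$ has degree at least $e-2grh^2$.

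There are finitely many such products. By \eqref{smooth} and the commutator formula, the hypothesis of Proposition \ref{transfer} holds with $K$ independent of $\phi$. Proposition \ref{star} now bounds $e$ by a constant $e_0$.

A cocycle representing $\phi$ is obtained from $Q_\lam$ by creation modes of currents and ghosts of total weight $e$. Their adjoints lower $F$ by at most $e$. So $\phi\perp F^{e_0+1}V$ by Proposition \ref{zero}(3). This proves the first assertion. By Proposition \ref{bar}, $R_V/(\xi)$ is then finitely generated and is a nilpotent extension of $\bar A/(\xi)$. Since $R_V$ is positively graded, it is finitely generated too.
\end{proof}

\section{Correlation functions at a point of the associated variety}
Let $s\in V$ be even, homogeneous and $G^b$-invariant. For $v\in\bar Q_\lam$, the $V^\lam$-component of $s_0v$ is $\zeta_s(\lam)v$, for a scalar $\zeta_s(\lam)$.

\begin{Pro}\label{small}
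Suppose that $s$ vanishes in the local ring of $R_V$ at some $y\in X_V$. Then, for $\mu\in P_+$ outside finitely many hyperplanes, $\zeta_s(N\mu)=o(N^{\Delta_s})$ as $N\to\infty$.
\end{Pro}

Let $\varphi:V\to\C$ be evaluation at $y$. For $m\ge1$ we have $\varphi(a_{(-m)}v)=\delta_{m,1}\varphi(a)\varphi(v)$. Fix finitely many homogeneous strong generators. A \emph{word} is a product $u=a^1_{(m_1)}\cdots a^k_{(m_k)}$ of their modes, and $\deg u=\sum(m_i+1)$. A \emph{monomial} is $u\vac$ with all $m_i<0$. In a \emph{centered} word, each $a^i$ is replaced by $a^i-\varphi(a^i)\vac$. Note that a commutator lowers the degree by at least one.

\begin{Lem}\label{est}
\begin{enumerate}
\item If $u$ is a centered word of length $k$ and $\deg u<k/2$, then $\varphi(u\vac)=0$.
\item Fix $m_0$ and $\kappa>0$. There is $C$ such that, for all large $L$, every word of length $k\le L$ with all $|m_i|\le m_0$ satisfies $|\varphi(u\vac)|\le C^kL^{(1+\kappa)\deg u}$.
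\end{enumerate}
\end{Lem}
\begin{proof}
(1) Allow modes of arbitrary elements of $\ker\varphi$, and give $a_{(m)}$ the order $m+\frac12$. The commutator of modes with indices $m,m'$ is a sum of modes of order less than $m+m'+1$, plus a scalar that occurs only if $m+m'+1\ge0$. A word of negative total order contains a negative mode. Move it to the left, where $\varphi$ kills it, and use induction on the length.

(2) We may assume $\deg u\ge0$, by (1). Let $c$ be the largest weight of a generator.

\emph{A bound in small weight.} There is $c_1$ with the following property. If $v$ is a monomial of weight at most $w$, where $w\ge2$, and $l\ge0$, then $a_{(l)}v$ is a combination $\sum\gamma_{v'}v'$ of monomials with
\begin{equation}\label{crude}
\sum|\gamma_{v'}|\,\varrho^{\deg v'}\le\varrho^{\deg v+l+1},\qquad\varrho=w^{c_1}.
\end{equation}
To see this, repeatedly commute the rightmost nonnegative mode to the vacuum, and expand the commutators into normally ordered words. Each step lowers the degree and the sum of the weights of the letters, so there are $O(w)$ steps. Each step raises the largest intermediate conformal weight by at most $2c$. So all lengths and indices in nonzero terms are $O(w)$. The coefficients produced by one step thus have total absolute value at most $w^{c_1}$, which gives \eqref{crude}.

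\emph{Separated points.} For monomials $v_j$ put $\Phi(v_1,\dots,v_k)=\varphi(v_1(z_1)\cdots v_k(z_k)\vac)$. If $v_i=a_{(-m)}v'$, the Ward identity reads
\begin{multline*}
\Phi=\delta_{m,1}\varphi(a)\Phi(\dots v'\dots)\\
+\sum_{j\ne i}\sum_{l\ge0}\pm\binom{-m}{l}(z_j-z_i)^{-m-l}\Phi(\dots v'\dots a_{(l)}v_j\dots).
\end{multline*}
In particular $\Phi$ is rational, with poles only on the diagonals. Start with generators, and always apply the identity to a $v_i$ of largest weight. Choose $\vartheta>1$ with $\vartheta^{\Delta_a-1}-1\le1-\vartheta^{-\Delta_a}$ for all generators $a$. Then $\sum_j\vartheta^{\Delta_{v_j}}$ never increases. So all the weights stay below some $w=O(\log L)$.

Suppose that $|z_i-z_j|\ge\sigma|i-j|$, where $\sigma$ is a large constant multiple of $\varrho\log L$. Then
\[
\sum_{j\ne i}\sum_{l\ge0}\bigl(2\varrho/|z_i-z_j|\bigr)^{m+l}\le\tfrac12\qquad(m\ge1).
\]
By \eqref{crude} and induction on the total weight, $|\Phi|\le C^{\sum\Delta_{v_j}}\varrho^{\sum\deg v_j}$. For generators this bound is exponential in $k$.

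Finally, integrate over nested circles with radii in $[\sigma L,2\sigma L]$, spaced by $\sigma$. This gives $|\varphi(u\vac)|\le C^k(\sigma L)^{\deg u}$. Since $\sigma$ is bounded by a power of $\log L$, (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Normalize $P=P_1$ so that $P_0$ acts on $\Weyl_\lam$ by $c(\lam)=(\lam,\lam+2\rho)$. Vectors $v\in\bar Q_\lam$ satisfy \eqref{smooth}, by Proposition \ref{bar}. Fix $a$ and $m$. For the first leg, $a_mv$ lies in a $\g[t]$-module with boundedly many layers, each a quotient of a sum of copies of $E\otimes E_\lam$, for a fixed $G$-module $E$. Hence $a_mv$ lies in the blocks $\lam+\nu$, with $\nu$ a weight of $E$, and
\begin{equation}\label{fusion}
\prod_\nu\bigl(P_0-c(\lam+\nu)\bigr)^{k_0}\,a_mv=0,
\end{equation}
with $k_0$ independent of $\lam$. Choose $\mu\ne0$ not orthogonal to any nonzero $\nu$ that occurs for $s_0$. Below, constants are independent of $N$.

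\emph{Test vectors.} All our algebras are defined over $\mathbb Q$. Let $Q^+\in\bar Q_\mu$ and $Q^-\in\bar Q_{\tau\mu}$ be rational highest and lowest weight vectors. Take rational generators that include $P$ and $Q^\pm$. Put $v_0=\vac$. Define $v_{N+1}$ by applying to $Q^+_{(-1)}v_N$ those factors of \eqref{fusion}, for $E=E_\mu$, with $\nu\ne\mu$ and $N\mu+\nu$ dominant. Cartan products are nonzero, so $v_N$ is a nonzero highest weight vector of $\bar Q_{N\mu}$. It is a combination of centered words of length $O(N)$, with bounded indices and with coefficients of total size $N^{O(N)}$, applied to $\vac$.

By Proposition \ref{bar}, $(Q^-_{\Delta_\mu})^Nv_N=\gamma_N\vac$ with $\gamma_N\ne0$. Rescaling each generator $a$ by $M^{2\Delta_a}$, for a suitable integer $M$, makes all the structure constants integral. So $\gamma_N$ is rational with denominator at most $C^N$, and $|\gamma_N|\ge C^{-N}$.

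\emph{A maximal word.} Let $\kappa>0$ be small and $m_0$ large. Put $R=N^{1+6\kappa}$ and $\varepsilon=N^{-\kappa}$. Among centered words of length $k\le N^{1+\kappa}$ with indices bounded by $m_0$, let $u$ maximize
\[
|\varphi(uv_N)|\big/\bigl(\varepsilon^kR^{\deg u}\bigr).
\]
The bound on $\gamma_N$ shows that the maximum is at least $N^{-O(N)}$. By Lemma \ref{est}, the numerator vanishes unless $\deg u\ge k/2-O(N)$, and it is at most $N^{O(N)}C^kN^{(1+2\kappa)\deg u}$. So the ratio is at most $N^{O(N)}(CN^{-\kappa})^k$. Hence the maximizing word has length $O(N)$. We may therefore append any centered word $u'$ of bounded length $k'$, with indices bounded by $m_0$, and obtain
\begin{equation}\label{max}
|\varphi(uu'v_N)|\le\varepsilon^{k'}R^{\deg u'}|\varphi(uv_N)|.
\end{equation}

\emph{Conclusion.} Fix $a$ and $m$. By \eqref{smooth}, $a_{(m)}v_N$ is a fixed finite combination of vectors $u'v_N$ with $\deg u'\le m+1$. If $a$ vanishes in the local ring at $y$, its class in $R_V$ lies in every power of the maximal ideal of $y$. We can then arrange that each $u'$ has either $\deg u'\le m$ or $\varepsilon^{k'}\le R^{-1}$. Taking $m_0$ large enough, \eqref{max} bounds $|\varphi(ua_{(m)}v_N)/\varphi(uv_N)|$ by $O(R^{m+1})$ in general, and by $O(R^m)$ for such $a$.

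Put $\lam=N\mu$. For $\nu\neq0$ the differences $c(\lam+\nu)-c(\lam)$ have exact order $N$. By \eqref{fusion}, projection onto $V^\lam$ gives
\[
\zeta_s(\lam)v_N=\sum_{j\le j_0}O(N^{-j})\,(\operatorname{ad}P_0)^j(s_0)\,v_N,
\]
where $j_0$ depends only on $s$. Now $(\operatorname{ad}P_0)^j(s_0)$ equals $(P_{(0)}^js)_{(\Delta_s+j-1)}$ plus modes of fixed elements with smaller indices. The element $P_{(0)}^js$ vanishes in the local ring at $y$, because $P_{(0)}$ is a derivation. Therefore
\[
|\zeta_s(N\mu)|\le C\sum_{j\le j_0}N^{-j}R^{\Delta_s+j-1}.
\]
This is $o(N^{\Delta_s})$ when $6\kappa(\Delta_s+j_0)<1$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}\label{end}
\begin{Pro}\label{full}
For $b\ge2$, the closed embedding $X\subset X_V$ of Proposition \ref{bar} is an equality, and $X$ is irreducible.
\end{Pro}
\begin{proof}
Any two components of $X_V$, equal or not, meet at a point with $\delta\ne0$. Otherwise $\delta^k=s_1+s_2$ for some $k$, where $s_i$ vanishes in the local ring at a general point of the $i$-th component. We may take the $s_i$ even, homogeneous and $G^b$-invariant. But for regular $\mu$ the number $\zeta_{\delta^k}(N\mu)$ has exact order $N^{k\Delta_\delta}$. This contradicts Proposition \ref{small}.

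We next find a component contained in $X$. By Proposition \ref{fg}, the fiber of $X_V$ over $\xi=0$ is the closure of the orbit $\mathcal M=(G/N)^b/T^{b-1}$, which has dimension $b\ell+r$. The space $\bar Q_\rho$ defines an equivariant map $\pi:X_V\to E_\rho^{\otimes b}$. All the legs have the same $P_1$, so taking the Poisson bracket with $P_1$ gives
\begin{equation}\label{flow}
\xi_k\pi=\xi_{k'}\pi\qquad(1\le k,k'\le b),
\end{equation}
where $\xi_k$ acts on the $k$-th factor.

Choose $y\in\mathcal M$ with $\pi(y)$ a lowest weight vector. Let $l$ be the lowest weight coordinate on $E_\rho$. For $\alpha>0$, let $l_{k,\alpha}$ be $l^{\otimes b}$ with the $k$-th factor replaced by $l\circ e_{-\alpha}$. Let $Y\subset X_V$ be defined by the $2b\ell$ equations $\xi_k\in\fb$ and $l_{k,\alpha}(\pi)=0$.

Apply $l_{k,\alpha}$ to \eqref{flow} with $k'\ne k$. On $Y$ the right side gives zero. Induction on the height of $\alpha$ then shows that $\xi_k\in\h$ near $y$. The $\xi_k$ have the same invariants, so near $y$ the image $\xi(Y)$ has dimension at most $r$. The fiber $Y\cap\mathcal M$ has dimension $r$ at $y$. Thus $\dim_yX_V\le2b\ell+2r$.

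The orbit $\mathcal M$ is isotropic in its leaf, so that leaf has dimension at least $2b\ell+2r$. Its closure $X'\subset X$ is therefore a component of $X_V$, of this dimension. Every component of $X_V$ meets $X'$ at a point with $\delta\ne0$. Being a Poisson subvariety, it contains the leaf of Proposition \ref{leaves}. By dimension, that leaf is dense in $X'$. Hence $X_V=X'$.
\end{proof}

\begin{Lem}\label{DS}
Let $U\in\KL$ be a conical vertex algebra, free over $U(\g_-)$. Let $2x$ be the neutral element of an $\mathfrak{sl}_2$-triple for $f$. Suppose that $U$ is strongly generated by the currents and a finite-dimensional graded $G$-module $E$ on which $L_0-x$ is positive. Then $H_f(U)$ is conical, it is strongly generated by lifts of $\g^f$ and $E$, and $R_{H_f(U)}=R_U\otimes_{\C[\g]}\C[S_f]$.
\end{Lem}
\begin{proof}
By \cite[\S4]{A2}, $H_f$ is exact on $\KL$, and the Li filtration of the complex $\mathcal C$ induces a filtration with
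\[
\gr H_f(U)=\gr U\otimes_{\C[\g_\infty]}\C[(S_f)_\infty].
\]
It remains to check that this filtration is finite in each weight.

Let $\mathfrak k$ be the span of the negative modes of the antighosts and of their differentials. It is a contractible differential graded Lie algebra, and $\mathcal C$ is free over it. So $\mathcal C\to\mathcal C/\mathfrak k\mathcal C$ is a quasi-isomorphism: compare both sides with the Chevalley complex, filtered by the original conformal weight, whose pieces are finite-dimensional.

The quotient is spanned by monomials in the negative modes of $E$, the currents of nonpositive $x$-degree, the neutral fields and the ghosts. All of these have positive weight for $L_0-x$. So the filtration of the quotient is finite in each weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Adding a puncture with principal label changes neither $\V_{g,\mathbf f}$, nor $X_{g,\mathbf f}$, nor \eqref{good}. This follows from Theorem \ref{Ara} and from $X_{n+1}\times_\g S\cong X_n$ \cite{BFN}. So we may assume $b\ge2$.

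By Propositions \ref{fg} and \ref{full}, $V$ is finitely strongly generated and $X_V=X_{g,b}$. Since $V/\g_-V$ is dual to the singular vectors, the generators other than the currents can be taken in copies of $E_\lam^{\otimes b}$ of positive weight at least $\Delta_\lam$. By \eqref{good}, their weights stay positive under the reductions.

For each leg, $H_1(\g_-,\D)=0$. This homology commutes with exact functors applied to the other legs. It therefore vanishes for $\V_n$, because $H_{DS}$ is faithful. It then vanishes for $V$, by Proposition \ref{exact}, and for the partial reductions of $V$. So these algebras are free over $U(\g_-)$ for each remaining leg.

Lemma \ref{DS}, applied one leg at a time, now gives finite strong generation and the associated variety $X_{g,\mathbf f}$. Slodowy slices are Poisson transversals. So $X_{g,\mathbf f}$ has finitely many leaves, by Proposition \ref{leaves}.
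\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The algebra $\V_{g,b}$ is conformal and conical, with a nondegenerate invariant form, so it is simple. Propositions \ref{fock} and \ref{exact} do not involve $b$. They show that its character is obtained from that of $\V_n$ by replacing, for each handle, the character of $L_\lam\otimes L_\lam$ with $e_\lam(u)e_\lam(u^{-1})$. Since $\ch L_\lam=e_\lam(-1)\ch\Weyl_\lam$, the formula follows from Theorem \ref{Ara}.
\end{proof}

\end{document}
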